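\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\title[Finitely generated maximal subgroups]{Finitely generated maximal subgroups of infinite index in $\mathrm{SL}_n(\mathbf Z)$, $n\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\Q}{{\mathbf{Q}}}
\newcommand{\R}{{\mathbf{R}}}
\renewcommand{\P}{{\mathbf{P}}}
\newcommand{\oK}{{\overline{K}}}
\newcommand{\SL}{{\operatorname{SL}}}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\PSL}{{\operatorname{PSL}}}
\newcommand{\Aut}{{\operatorname{Aut}}}
\newcommand{\Out}{{\operatorname{Out}}}

\begin{document}

\begin{abstract}
Margulis and Soifer asked whether a maximal subgroup of infinite index in $\SL_3(\Z)$, or more generally in $\SL_n(\Z)$, can be finitely generated. We show that the answer is positive for every $n\ge 3$, and that the subgroup can even be virtually free. The same holds in every subgroup of finite index, with infinitely many conjugacy classes of examples. In particular, every torsion free subgroup of finite index in $\SL_3(\Z)$ has a maximal subgroup which is free of finite rank.
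\end{abstract}

\maketitle

\section{Introduction}

A proper subgroup $M<\Gamma$ is \emph{maximal} exactly when the action $\Gamma\curvearrowright\Gamma/M$ is \emph{primitive}, meaning that it preserves no nontrivial partition. Thus the primitive actions of a group on infinite sets are described by its maximal subgroups of infinite index.

Answering a question of Platonov about $\SL_n(\Z)$, Margulis and Soifer \cite{MS81} found such subgroups in every finitely generated linear group that is not virtually solvable. Gelander and Glasner \cite{GG08} determined which countable nontorsion linear groups have a faithful primitive action. They then showed in \cite{GG13} that the groups of almost simple type, $\PSL_n(\Z)$ among them, have uncountably many. The number of maximal subgroups in these groups is now known to be $2^{\aleph_0}$, by Gelander and Meiri \cite{GM} for $\SL_n(\Z)$ and by Akhmedov \cite{Akh} in general. See \cite{GGS} for a survey.

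These existence theorems rest on Zorn's lemma and say little about the structure of the subgroups that they produce. Margulis and Soifer \cite{MS79} asked whether such a subgroup can be \emph{finitely generated}. The question is recorded for $\SL_3(\Z)$ in \cite[Question 9.3]{GG08}, and for $\SL_n(\Z)$, $n\ge3$, in \cite[Section 7]{GM}. These groups do contain finitely generated free subgroups which are profinitely dense \cite{SV,AGS}, and any maximal subgroup above one of them has infinite index. The difficulty is that the free groups produced by ping-pong usually leave room for more and more players.

Theorem \ref{thm:main} below answers the question in every dimension: \emph{for each $n\ge 3$, every subgroup of finite index in $\GL_n(\Z)$ has infinitely many conjugacy classes of finitely generated, virtually free, maximal subgroups of infinite index.}

To prove it we construct a ping-pong group $H$ that leaves no room for another player. We take the reflection group of an ideal hyperbolic polygon in $\GL_2(\Z)<\GL_n(\Z)$ and alter some of its generators so that it becomes profinitely dense. Its limit set in $\P^{n-1}(\R)$ still meets every hyperplane. Along parts of the polygon we place affine reflection groups, called \emph{traps}, in which every integer vector of a certain open cone has an infinite stabilizer. By a theorem of Venkataramana, such a vector cannot be the center of a transvection in an overgroup of $H$ that has infinite index in $\GL_n(\Z)$. Together these two facts force every such overgroup to be a finite extension of $H$.

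The use of Venkataramana's theorem to control overgroups is taken from \cite{GM}. For $n=3$ our groups are relatives of Schwartz's Pappus groups \cite{Sch}, of Barbot's representations \cite{Bar} and of the triangle reflection groups of Lee, Lee and Stecker \cite{LLS}. These works suggested the geometry, although none of their results is needed. Large stabilizers for an affine action of a free group on $\Z^2$ appear, for another purpose, in \cite{YZ}.

\section{Reflection groups of polygons}

Throughout, $n=m+2\ge3$ and $V=\R^n=E\oplus\R^m$ with $E=\R^2$. Vectors are written $x=(\xi,c)$, the Euclidean norm is $|\cdot|$, and $[u,u']=\det(u,u')$ for $u,u'\in E$.

\subsection{Thin groups and transvections}

For a vector $v$ and a linear form $f$, let $v\otimes f$ be the map $x\mapsto f(x)v$. If $v,f\neq0$ and $f(v)=0$, then $1+v\otimes f$ is a \emph{transvection} with \emph{center} $\R v$ and \emph{axis} $\ker f$.

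\begin{definition}
A subgroup $\Delta<\GL_n(\Z)$ is \emph{thin} if it has infinite index and $\Delta\cap\SL_n(\Z)$ is Zariski dense in $\SL_n$. We denote by $\mathcal C(\Delta)\subset\P(V)$ the set of centers of the transvections in $\Delta$.
\end{definition}

We use Venkataramana's theorem in the form given in \cite[Section 2]{GM}.

\begin{theorem}[\cite{Ven}]\label{thm:V}
Let $n\ge3$. If a Zariski dense subgroup of $\SL_n(\Z)$ contains a transvection and another unipotent element which together generate $\Z^2$, then it has finite index.
\end{theorem}

\begin{lemma}\label{lem:V}
Let $t,t'$ be transvections in a thin group. If the center of $t'$ lies in the axis of $t$, then they have the same center and the same axis.
\end{lemma}

\begin{proof}
Write $t=1+v\otimes f$ and $t'=1+v'\otimes f'$, with $f(v')=0$. If $f'(v)\ne0$, then $v,v'$ are independent and $t'tt'^{-1}=1+(v+f'(v)v')\otimes f$ generates $\Z^2$ with $t$, contradicting Theorem \ref{thm:V}. So $f'(v)=0$. Then $t$ and $t'$ commute, and they generate $\Z^2$ unless $v\otimes f$ and $v'\otimes f'$ are proportional.
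\end{proof}

\subsection{Polygons}

\begin{definition}
A \emph{polygon} with $k\ge3$ sides is a sequence $(v_i,f_i)_{i\in\Z}$ of integer vectors and integer linear forms such that
$$(v_{i+k},f_{i+k})=(-v_i,-f_i),\qquad f_i(v_i)=0,\qquad d_i:=-f_{i+1}(v_i)\in\{1,2\}.$$
Its vertices and sides are indexed modulo $k$, and side $i$ has endpoints $i$ and $i+1$. The \emph{reflection} in side $i$ is
$$r_i=1+\frac{2}{d_i}\,v_i\otimes f_{i+1}\in\GL_n(\Z).$$
The \emph{group} of the polygon is $H=\langle r_0,\dots,r_{k-1}\rangle$, and its \emph{cusps} are the lines $\R wv_i$ with $w\in H$.
\end{definition}

The involution $r_i$ negates $v_i$ and $f_{i+1}$, and fixes $v_{i+1}$ and $f_i$. Multiplying $r_i$ by its conjugate under $r_{i-1}$ gives
\begin{equation}\label{eq:t}
t_i:=(r_ir_{i-1})^2=1-\frac{4f_{i+1}(v_{i-1})}{d_{i-1}d_i}\,v_i\otimes f_i .
\end{equation}

\begin{example}
Suppose that $u_0,\dots,u_k=-u_0$ in $\Z^2$ make half a turn counterclockwise, with $[u_i,u_{i+1}]\in\{1,2\}$. Then $v_i=(u_i,0)$ and $f_i(\xi,c)=[u_i,\xi]$ form a polygon. Its group lies in $\GL_2(\Z)$, and $r_i$ acts on the hyperbolic plane as the reflection in the geodesic from $\R u_i$ to $\R u_{i+1}$.
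\end{example}

\subsection{Polygons of ping-pong type}

\begin{definition}
A polygon is of \emph{ping-pong type} if there are seminorms $\|\cdot\|_i=\|\cdot\|_{i+k}$ on $V$, with $\|v_{i-1}\|_i=\|v_i\|_i=0$, for which the closed convex cones
$$K_i=\{x\in V:\ f_i(x)\ge\|x\|_i,\ \ -f_{i+1}(x)\ge\|x\|_{i+1}\}$$
satisfy
\begin{equation}\label{eq:P}
-f_j(x)>\|x\|_j\qquad\text{whenever } 0\ne x\in K_i \text{ and } i+1<j<i+k.
\end{equation}
\end{definition}

In this case $K_i$ contains no line, and its image $\oK_i\subset\P(V)$ is a compact convex subset of an affine chart, depending only on the side $i$. Put $\omega_j(x)=|f_j(x)|-\|x\|_j$. This function is invariant under $r_{j-1}$ and $r_j$. It is nonnegative on every $K_i$, and positive on $K_i\setminus\{0\}$ unless $j$ is an endpoint of side $i$.

\begin{lemma}\label{lem:pp}
For a polygon of ping-pong type:
\begin{enumerate}
\item $f_j(v_i)<0$ for $i<j<i+k$. In particular $t_i$ is a transvection, and every cusp belongs to $\mathcal C(H)$.
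\item $K_i$ contains $v_i$ and $v_{i+1}$, and has nonempty interior.
\item If $i\neq i'$ are sides, then $r_i\oK_{i'}\subset\oK_i$. If also $i'\ne i''$ and the three sides have no common endpoint, then $r_ir_{i'}\oK_{i''}$ lies in the interior of $\oK_i$.
\item $H=\langle r_0\rangle*\dots*\langle r_{k-1}\rangle$, and every cusp lies in some $\oK_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly $v_i\in K_i$, which gives (1). Applying \eqref{eq:P} to $v_{i+1}\in K_{i+1}$ with $j=i+k$ gives $f_i(v_{i+1})>\|v_{i+1}\|_i$. Hence $v_{i+1}\in K_i$, and $v_i+v_{i+1}$ is an interior point.

The set $K_i\cup-K_i$ is defined by $\omega_i,\omega_{i+1}\ge0$ and $f_if_{i+1}\le0$. On $K_{i'}$ we have $f_if_{i+1}\ge0$. Since $r_i$ negates this product and preserves $\omega_i,\omega_{i+1}$, the first part of (3) follows. For the second, let $0\ne x\in K_{i''}$ and let $j$ be an endpoint of side $i$. Then $\omega_j(r_ir_{i'}x)=\omega_j(r_{i'}x)$. If $j$ is not an endpoint of $i'$, this is positive because $r_{i'}x\in\pm K_{i'}$. Otherwise it equals $\omega_j(x)$, which is positive because $j$ is not an endpoint of $i''$.

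Each line $\R v_j$ lies in two of the sets $\oK_i$, so by (3) a nonempty reduced word beginning with $r_i$ maps it into $\oK_i$. If $j$ is not an endpoint of side $i$, then $\R v_j\notin\oK_i$, so the word is not the identity. This proves (4).
\end{proof}

\begin{lemma}\label{lem:hyp}
For a polygon of ping-pong type, every hyperplane of $V$ contains either a cusp or an irrational line which is a limit of cusps.
\end{lemma}

\begin{proof}
Let $\varphi$ be a linear form vanishing on no cusp. Say that side $i$ is \emph{crossed at} $w\in H$ if $\varphi(wv_i)\varphi(wv_{i+1})<0$. Since $v_k=-v_0$, some side is crossed at each $w$. If side $i$ is crossed at $w$, it is not crossed at $wr_i$. So there are sides $i_1,i_2,\dots$, with $i_{l+1}\ne i_l$, such that $i_l$ is crossed at $w_l=r_{i_1}\cdots r_{i_{l-1}}$. The compact sets $B_l=w_l\oK_{i_l}$ decrease, and each contains a cusp and meets $\ker\varphi$.

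Suppose that from some index $l$ on the sides alternate as $j,j-1,j,\dots$. Then $j$ is crossed at $w_lt_j^N$ for all $N\ge0$. But by \eqref{eq:t} and Lemma \ref{lem:pp}(1), we have $t_j^Nv_j=v_j$ and $t_j^Nv_{j+1}=v_{j+1}+N\kappa v_j$ with $\kappa>0$. For large $N$ this is a contradiction.

Hence the set $L$ of indices $l$ for which $i_l,i_{l+1},i_{l+2}$ have no common endpoint is infinite. For $l\in L$ the pair $(B_l,B_{l+2})$ is the image under $w_l$ of one of the finitely many pairs $(\oK_i,r_ir_{i'}\oK_{i''})$ of Lemma \ref{lem:pp}(3). By Birkhoff's theorem \cite{Bir}, the inclusion of one bounded convex domain as a relatively compact subset of another contracts the Hilbert metrics by a factor less than $1$. Therefore $\bigcap B_l$ is a single line. It lies in $\ker\varphi$ and is a limit of cusps.

Suppose that this line is spanned by an integer vector $x\in K_{i_1}$. For $l\in L$ the vector $w_l^{-1}x$ has norm at least $1$, and its direction lies in a fixed compact subset of the interior of $\oK_{i_l}$. So there is a ball $U$ about $0$, independent of $l\in L$, such that $w_l^{-1}x+U$ misses $0$ and projects into $\oK_{i_l}$. By connectedness $x+w_lU\subset K_{i_1}$. Thus $w_lU\subset(K_{i_1}-x)\cap(x-K_{i_1})$, which is bounded since $K_{i_1}$ contains no line. This is impossible, as the $w_l$ are distinct integer matrices.
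\end{proof}

\subsection{An affine triangle and its traps}\label{sec:trap}

In this subsection $n=3$. Consider the triangle
$$\begin{array}{lll}
v_0=(1,0,0),& v_1=(1,1,0),& v_2=(0,1,0),\\
f_0=\xi_2,& f_1=\xi_2-\xi_1-c,& f_2=-\xi_1.
\end{array}$$
Its group $G$ preserves the coordinate $c$. Through $E$ it acts on the hyperbolic plane as the reflection group of an ideal triangle. The latter is the free product of its three reflections, so $G$ acts simply transitively on the triangles of the Farey tessellation.

Represent each vertex $q\in\P^1(\Q)$ by a primitive vector $u_q$, and put $d(q,q')=|[u_q,u_{q'}]|$. The Farey edges are the pairs with $d(q,q')=1$. Each $q$ is the image, under some $g\in G$, of a unique vertex $i\in\Z/3$ of the triangle. We call $i$ the \emph{type} of $q$; it is determined by $u_q$ modulo $2$. The stabilizer $\langle r_{i-1},r_i\rangle$ of vertex $i$ preserves $\pm f_i$. So $u_q$ determines a form
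$$f_q=\pm f_i\circ g^{-1},\qquad f_q(\xi,c)=[u_q,\xi]+b_qc,\qquad b_q\in\Z.$$
By \eqref{eq:t} the transvection $t_q=1+4(u_q,0)\otimes f_q$ generates a subgroup of finite index in the stabilizer of $q$.

Orient each Farey edge $q\to q'$ so that the type increases by one, and call $q'$ a \emph{successor} of $q$. If signs are chosen so that $[u_q,u_{q'}]=1$, the reflection of $G$ in this edge is $1+2(u_q,0)\otimes f_{q'}$. We need three identities.
\begin{enumerate}
\item[(i)] If $q,q',q''$ span a Farey triangle, then $c=\pm f_q\pm f_{q'}\pm f_{q''}$.
\item[(ii)] If $q'$ is one successor of $q$, then the successors of $q$ are represented by the vectors $u_{q'}+2lu_q$, $l\in\Z$, and their forms are $f_{q'}+2lf_q$.
\item[(iii)] If $q^-\to q\to q^+$, then $c=Nf_q\pm f_{q^-}\pm f_{q^+}$, where $N$ is odd and $|N|=d(q^-,q^+)$.
\end{enumerate}
Indeed, (i) is a translate of $c=f_0-f_1+f_2$. For (ii), the successors of vertex $i$ form one orbit of its stabilizer, and $f_{i+1}\circ r_i=-f_{i+1}$, $f_{i+1}\circ r_{i-1}=f_{i+1}-2f_i$. For (iii), apply (i) to a triangle on the edge $q^-\to q$, whose third vertex is a successor of $q$, and then apply (ii). Evaluating at $(u_{q^-},0)$ gives $|N|$.

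Put $D=12^{11}$.

\begin{definition}
A \emph{trap} is a directed Farey path from $(1,0)$ to $(0,1)$, represented by vectors in the closed first quadrant, such that each of its edges $u\to u'$ satisfies $[u,u']=1$ and
\begin{equation}\label{eq:trap}
|[p,u+u']|>D\qquad\text{for } p\in\{(1,0),(0,1)\}\setminus\{u,u'\}.
\end{equation}
\end{definition}

Traps exist. Start with $(1,0)\to(1,1)\to(0,1)$. Any edge $u\to u'$ can be subdivided into the directed path
$$u\to 2u+u'\to u+u'\to u+2u'\to u'.$$
Subdivide the first and the last edge repeatedly, until they satisfy \eqref{eq:trap}. The endpoints of all other edges have positive coordinates, so $D$ rounds of subdividing those edges complete the construction.

Fix a trap. Let $\Pi$ be the ideal polygon spanned by its vertices, and let $G'<G$ be generated by the reflections in its edges. These are all the sides of $\Pi$ except the one joining $(0,1)$ to $(1,0)$. The \emph{tiles} $g\Pi$, $g\in G'$, are glued along these sides in the pattern of a tree, and distinct vertices of $\Pi$ are not $G'$-equivalent. Call a vertex of a tile \emph{terminal} if it is $G'$-equivalent to $(1,0)$ or $(0,1)$, and \emph{inner} otherwise. If $q$ is inner, then $G'$ contains a nontrivial power of $t_q$, and every Farey neighbor of $q$ is a vertex of a tile.

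\begin{lemma}\label{lem:sep}
Distinct terminal vertices $p,p'$ satisfy $d(p,p')=1$ or $d(p,p')>D$.
\end{lemma}

\begin{proof}
Choose tiles containing $p$ and $p'$ at minimal distance in the tree. We may assume that the first is $\Pi$. If they coincide, then $d(p,p')=1$. Otherwise the second lies beyond an edge $u\to u'$ of the trap, and by minimality neither $p$ nor $p'$ is an endpoint of this edge. So $p'$ is represented by a combination of $u,u'$ with positive integer coefficients, while $[u_p,u]$ and $[u_p,u']$ have the same sign. Now use \eqref{eq:trap}.
\end{proof}

The next proposition is the arithmetic heart of the paper. Its proof runs a Euclidean algorithm on the numbers $f_q(x)$. Because of the term $c$ in (iii), the algorithm branches often enough to avoid the terminal vertices forever.

\begin{proposition}\label{prop:trap}
Let $x=(\xi,c)\in\Z^3$ with $c\ne0$. If $|f_q(x)|\le|c|/8$ for some inner vertex $q$, then $x$ is fixed by an element of infinite order in $G'$.
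\end{proposition}

\begin{proof}
Put $h(z)=|f_z(x)/c|$ and $\delta(z)=\frac14-h(z)$. If $h$ vanishes at an inner vertex $z$, we can take a power of $t_z$. So assume that it does not.

Call a vertex $z$ \emph{low} if $h(z)\le\frac14$. By (i), no Farey triangle has three low vertices. Since every longer cycle in the Farey graph has a chord, the subgraph induced on the low vertices is a forest.

By (ii), for each low inner vertex $z$ we can choose successors $z',z''$ with
$$d(z',z'')=2,\qquad h(z')\le h(z),\qquad h(z'')=2h(z)-h(z').$$
Then $z'$ is low. Call $z$ a \emph{fork} if $z''$ is low as well. If $z$ is not a fork, then
\begin{equation}\label{eq:nofork}
h(z)>\tfrac18\qquad\text{and}\qquad\delta(z')>2\delta(z).
\end{equation}
In particular the given vertex $q$ is a fork.

We claim that from every fork $z$ a nonempty directed path of low vertices leads to a fork. Put $z_{-1}=z$, let $z_0$ be either $z'$ or $z''$, and define $z_{i+1}=z_i'$ for $i\ge0$ as long as $z_i$ is inner and is not a fork. At each such step (iii) gives
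\begin{equation}\label{eq:odd}
1=N_ih(z_i)\pm h(z_{i-1})\pm h(z_{i+1}),
\end{equation}
with $N_i$ odd and $|N_i|=d(z_{i-1},z_{i+1})$. By \eqref{eq:nofork}, $|N_i|\le11$. If $z_2$ is defined, multiplying \eqref{eq:odd} for $i=1$ by $4$ shows that $4\bigl(N_1\delta(z_1)\pm\delta(z_0)\pm\delta(z_2)\bigr)$ is an odd integer. As $0\le\delta(z_0)\le\delta(z_1)\le\delta(z_2)$, this gives $\delta(z_2)\ge\frac1{52}$. If $z_6$ were defined, \eqref{eq:nofork} would give $\delta(z_6)>\frac{16}{52}>\frac14$, which is absurd. So the process stops at a fork or a terminal vertex, at most six edges from $z$.

Suppose that both choices of $z_0$ lead to terminal vertices, $p$ and $p'$. Joining the two paths at $z$ gives a path of low vertices from $p$ to $p'$, of length between $2$ and $12$. Three consecutive vectors $u^-,u,u^+$ along it satisfy $u^+=\pm u^-+Nu$ with $1\le|N|\le11$. By induction $d(p,p')\le12^{11}=D$. The path does not backtrack and lies in an induced forest, so $p$ and $p'$ are distinct and nonadjacent. This contradicts Lemma \ref{lem:sep} and proves the claim.

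A directed path in a forest never returns to a vertex, so there are infinitely many low inner vertices. Hence there are an inner vertex $y$ of $\Pi$ and elements $g_1,g_2,\ldots\in G'$ such that the vertices $g_jy$ are distinct and
$$0<|f_y(g_j^{-1}x)|\le|c|/4.$$
Let $t\in G'$ be a nontrivial power of $t_y$. The integer vectors with last coordinate $c$ and a given nonzero value of $f_y$ form a coset of $\Z(u_y,0)$, on which $t$ acts by a nontrivial translation. So the vectors $g_j^{-1}x$ lie in finitely many $\langle t\rangle$-orbits, and after passing to a subsequence $g_j^{-1}x=t^{l_j}g_1^{-1}x$. The elements $g_jt^{l_j}g_1^{-1}$ fix $x$, and they are distinct because they send $g_1y$ to $g_jy$. Finally, an infinite subgroup of the virtually free group $G'$ contains an element of infinite order.
\end{proof}

\section{The main theorem}

\begin{theorem}\label{thm:main}
Let $n\ge3$ and let $\Gamma$ be a subgroup of finite index in $\GL_n(\Z)$, for instance $\SL_n(\Z)$. Then $\Gamma$ has infinitely many pairwise nonconjugate maximal subgroups of infinite index which are finitely generated and virtually free.
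\end{theorem}

\begin{remark}
If $\Gamma$ is torsion free, these subgroups are free of finite rank, by Stallings' theorem \cite{Sta}. The theorem fails for $n=2$, because finitely generated subgroups of a virtually free group are closed in the profinite topology.
\end{remark}

\begin{remark}
Of the uncountably many maximal subgroups of infinite index in $\SL_n(\Z)$, only countably many can be finitely generated. So they are not all isomorphic, which answers another question from \cite[Section 7]{GM}.
\end{remark}

\begin{remark}
The kernel of $\Aut(F_n)\to\GL_n(\Z)$ is finitely generated \cite{Mag}. Hence $\Aut(F_n)$ and $\Out(F_n)$ also have finitely generated maximal subgroups of infinite index for all $n\ge3$.
\end{remark}

\begin{proof}[Proof of the Theorem]
We construct a polygon whose group $H$ has the following property: its commensurator in $\GL_n(\Z)$ meets $\Gamma$ in a subgroup of the required kind.

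Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, let $T\ge1$ be an integer to be chosen, and let $e_1,\dots,e_m$ be the standard basis of $\Z^m$. We list primitive vectors $u_0=(0,-1),u_1,\dots,u_k=(0,1)$, with labels $a_i,b_i\in\Z^m$ which are zero unless specified. The list has four parts, each beginning at the last vector of the previous one.
\begin{itemize}
\item \emph{The near part.} Start with
$$(0,-1),\ (1,-m-2),\ (1,-m-1),\ \dots,\ (1,0),$$
and insert $2u+u'$ between each of the $m+3$ consecutive pairs $u,u'$. The first three inserted vectors are unlabelled. The others get the labels $a=e_1,\dots,e_m$.
\item The vectors $(1,0),\ A(1,0),\ \dots,\ A^T(1,0)$.
\item \emph{The far part.} Start with
$$(1,0),\ (1,1),\ \dots,\ (1,2m-1),\ (0,1).$$
For $s=1,\dots,m$, join the $s$-th consecutive pair $u,u'$ by the image of the trap of Section \ref{sec:trap} under the matrix with columns $u,u'$. The image of a vertex $q$ gets the label $b=b_qe_s$, which vanishes at both ends. Between the $(m+s)$-th pair $u,u'$ insert $u+2u'$, with the label $b=e_s$. Finally apply $A^T$ to all these vectors, keeping the labels.
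\item The vectors $A^T(0,1),\ \dots,\ A(0,1),\ (0,1)$.
\end{itemize}
These vectors make half a turn counterclockwise, and $[u_i,u_{i+1}]\in\{1,2\}$. Extend $u_i,a_i,b_i$ to all $i\in\Z$ by changing signs under $i\mapsto i+k$, and set
$$v_i=(u_i,a_i),\qquad f_i(\xi,c)=[u_i,\xi]+b_i\cdot c.$$
Since $b_i\cdot a_i=b_{i+1}\cdot a_i=0$, this is a polygon, with $d_i=[u_i,u_{i+1}]$. Let $H$ be its group. The reflections along the $s$-th trap generate a subgroup $G_s'<H$. After a change of basis in $\Z^2$, it acts on the coordinates $(\xi,c_s)$ as $G'$ does, and it fixes the other coordinates.

\subsubsection*{First step}
\emph{For large $T$ the polygon is of ping-pong type.}

Let $L_j:E\to\R^m$ be the linear map with $L_ju_{j-1}=a_{j-1}$ and $L_ju_j=a_j$. For a small $\eta>0$ put
$$\|(\xi,c)\|_j=\eta\,|u_j|\,|c-L_j\xi|.$$
Given $\eta$, take $T$ so large that $|b_j|\le\eta^2|u_j|$ for all $j$. In this step $C$ and $\sigma$ denote positive constants independent of $\eta$ and $T$, and the value of $C$ may change from line to line.

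Let $\bar u_i=u_i/|u_i|$, and let $\beta_i\le\pi/2$ be the angle from $u_i$ to $u_{i+1}$. The ratios $|u_{i+1}|/|u_i|$ lie in $[1/C,C]$. In the far part this holds because $|A^Tu|$ is comparable to the $T$-th power of the top eigenvalue of $A$, for each fixed $u\neq0$ in the first quadrant. Since $\sin\beta_i=d_i/(|u_i||u_{i+1}|)$, the ratios $\beta_{i+1}/\beta_i$ also lie in $[1/C,C]$.

Fix $i+1<j<i+k$. Put $\beta=\beta_i$, and let $\alpha$ and $\gamma$ be the angles from $u_{i+1}$ to $u_j$ and from $u_j$ to $-u_i$. Then $\alpha+\beta+\gamma=\pi$, both $\alpha$ and $\gamma$ are at least $\beta/C$, and
$$\bar u_j=\lambda\bar u_{i+1}-\mu\bar u_i,\qquad \lambda=\frac{\sin\gamma}{\sin\beta},\qquad\mu=\frac{\sin\alpha}{\sin\beta}.$$
It follows that
$$\lambda+\mu=\frac{\sin(\beta/2+\min(\alpha,\gamma))}{\sin(\beta/2)}\ge1+\sigma.$$
As $|\lambda-\mu|\le1$, we also get $\lambda+\mu\le C\min(\lambda,\mu)$.

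Let $0\ne x=(\xi,c)\in K_i$, and put
$$P=[\bar u_i,\xi],\quad Q=-[\bar u_{i+1},\xi],\quad S=|P|+|Q|,\quad W=\mu|P|+\lambda|Q|,\quad\rho=\eta|c|.$$
Then $-[\bar u_j,\xi]=\mu P+\lambda Q$, and
$$|\xi|\le S/\sin\beta,\qquad S\le(\lambda+\mu)S\le CW.$$
A map $L_l$ can be nonzero only in the near part, where its norm is at most $C$ and $\beta_{l-1},\beta_l\ge1/C$. Hence $|L_i\xi|,|L_{i+1}\xi|\le CS$. If $L_j\ne0$, then $\alpha,\gamma\ge1/C$, so that $\sin\alpha,\sin\gamma\ge1/C$ and $|\xi|\le CW$. Thus in all cases $|L_j\xi|\le CW$.

The inequalities defining $K_i$ now give $P,Q\ge(1-\eta)\rho-C\eta S$. For $\eta\le\frac12$ this implies $\rho\le CS$. Consequently $W>0$, and $P,Q\ge\rho-C\eta S$. In particular $P\ge|P|-C\eta S$, and likewise for $Q$. So we have the two estimates
$$\mu P+\lambda Q\ge(1+\sigma)\rho-C\eta W,\qquad \mu P+\lambda Q\ge W-C\eta W.$$
Averaging them with weights $\frac1{1+\sigma}$ and $\frac{\sigma}{1+\sigma}$, we obtain
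$$\frac{-f_j(x)-\|x\|_j}{|u_j|}\ \ge\ \mu P+\lambda Q-\rho-C\eta W\ \ge\ \Bigl(\frac{\sigma}{1+\sigma}-C\eta\Bigr)W.$$
For small $\eta$ this is positive, which proves \eqref{eq:P}. Fix such an $\eta$, and any sufficiently large $T$. By Lemma \ref{lem:pp}, $H$ is virtually free. In particular it has infinite index in $\GL_n(\Z)$.

\subsubsection*{Second step}
\emph{$H$ is profinitely dense in $\GL_n(\Z)$.}

Let $\widehat H$ be the closure of $H$ in $\GL_n(\widehat\Z)$. Let $u_i$ be one of the three unlabelled inserted vectors of the near part, namely
$$(1,-m-4),\qquad(3,-3m-5),\qquad(3,-3m-2).$$
Then $r_ir_{i-1}$ lies in $\SL_2(\Z)$ and negates $u_i$. By \eqref{eq:t} it acts on $E$ as $-U_i$, where $U_i=1+u_i\otimes[u_i,\cdot\,]$. The closure of $\langle U_i\rangle$ contains $1+z\,u_i\otimes[u_i,\cdot\,]$ for every $z\in\widehat\Z=\prod\Z_p$. The determinants of the first vector with the other two are $7$ and $10$, so for each prime $p$ two of the three vectors form a basis of $\Z_p^2$. Hence the $U_i$ generate a dense subgroup of $\SL_2(\widehat\Z)$. The closed subgroup generated by the $-U_i$ therefore has index at most two. It contains $-1$, which is a square, and so it is all of $\SL_2(\widehat\Z)$. Together with $r_0$, this shows that $\GL_2(\Z)<\widehat H$.

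If $a_i=e_s$, then $d_i=2$, and $r_i$ differs by an element of $\GL_2(\Z)$ from
$$(\xi,c)\mapsto(\xi,\ c+[u_{i+1},\xi]e_s).$$
If $u_{i+1}$ is the vector inserted in the $(m+s)$-th pair of the far part, then again $d_i=2$, and $r_i$ differs by an element of $\GL_2(\Z)$ from
$$(\xi,c)\mapsto(\xi+c_su_i,\ c).$$
Conjugating by $\GL_2(\Z)$, we find in $\widehat H$ the elementary matrices in positions $(s+2,1)$ and $(1,s+2)$. Thus $\GL_n(\Z)<\widehat H$. For $n\ge3$ every subgroup of finite index in $\SL_n(\Z)$ contains a principal congruence subgroup \cite{BLS,Men}, so $H$ is profinitely dense. Moreover $H\cap\SL_n(\Z)$ is Zariski dense, since it is dense in $\SL_n(\Z_p)$.

\medskip

In the next two steps, $\Delta$ is any subgroup of infinite index in $\GL_n(\Z)$ which contains a subgroup of finite index in $H$. Then $\Delta$ is thin, it contains a positive power of each element of $H$, and $\mathcal C(\Delta)$ contains all the cusps.

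\subsubsection*{Third step}
\emph{There is a constant $R$ such that $|c|\le R|f_0(x)|$ whenever $x=(\xi,c)$ spans a line in $\mathcal C(\Delta)$.}

Let $t=1+\kappa v_0\otimes f_0\in\Delta$ be a nontrivial power of $t_0$, and note that $v_0\in E$. We may take $x\in\Z^n$. If $f_0(x)=0$, then $x\in\R v_0$ by Lemma \ref{lem:V}, so $c=0$. Assume therefore that $f_0(x)\neq0$.

For each $s$ fix an inner vertex $j(s)$ of the $s$-th trap. The vectors $t^lx$, $l\in\Z$, span lines in $\mathcal C(\Delta)$ and have the same component $c$. The numbers $f_{j(s)}(t^lx)$ form an arithmetic progression with nonzero difference $\kappa f_{j(s)}(v_0)f_0(x)$. Put $R=8m\max_s|\kappa f_{j(s)}(v_0)|$, and suppose that $|c|>R|f_0(x)|$. Choose $s$ with $|c_s|$ maximal. Replacing $x$ by a suitable $t^lx$, we get
$$|f_{j(s)}(x)|\le|c_s|/8.$$
By Proposition \ref{prop:trap}, $x$ is fixed by an element $g\in G'_s$ of infinite order. Passing to a power, we may assume that $g\in\Delta$ and that $g|_E$ is a parabolic or hyperbolic element of $\SL_2(\Z)$.

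In the parabolic case $g$ fixes a Farey vertex, so a power of $g$ is a transvection with center in $E$. Its axis contains $x$, and Lemma \ref{lem:V} gives $x\in E$.

In the hyperbolic case, let $1+x\otimes\varphi$ be a transvection in $\Delta$. Its conjugate by $g$ has the same center, hence by Lemma \ref{lem:V} the same axis, so $\varphi\circ g=\pm\varphi$. Since $g|_E$ has no eigenvalue $\pm1$, the form $\varphi$ vanishes on $E$. In particular $\varphi(v_0)=0$, and Lemma \ref{lem:V} gives $x\in\R v_0$.

Both cases contradict $c\ne0$.

\subsubsection*{Fourth step}
\emph{$\Delta\cap H$ has finite index in $\Delta$.}

Let $\ell\in\mathcal C(\Delta)$. By Lemma \ref{lem:V}, the transvections of $\Delta$ with center $\ell$ share one axis $\ker\varphi$, with $\varphi$ a primitive integer form, and this axis contains no other line of $\mathcal C(\Delta)$. Define
$$Y(\ell)=\{x+\ell\ :\ \R x\in\mathcal C(\Delta),\ |\varphi(x)|=1\}\subset V/\ell.$$
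This set spans $V/\ell$, because $\Delta$ acts irreducibly on $V$.

We claim that if $Y(\ell)$ is bounded, then $\ell$ is a cusp. Indeed, in that case there is $R'$ such that $\operatorname{dist}(x,\ell)\le R'|\varphi(x)|$ on all cusps, and hence on all limits of cusps. So the rational line $\ell$ is the only cusp or limit of cusps that $\ker\varphi$ can contain. The claim follows from Lemma \ref{lem:hyp}.

Let $\ell_0=\R v_0$. Since $(f_0,c)$ are coordinates on $V/\ell_0$, the third step says that $Y(\ell_0)$ is bounded. So is $Y(g\ell_0)=gY(\ell_0)$ for every $g\in\Delta$. Thus the orbit $\Delta\ell_0$ consists of cusps, and is a finite union of $(\Delta\cap H)$-orbits.

Let $\ell=\R v$ be in this orbit and let $\Sigma$ be its stabilizer in $\Delta$. On $V/\ell$ the group $\Sigma$ preserves both a lattice and the bounded spanning set $Y(\ell)$, so it acts through a finite group. Hence a subgroup of finite index in $\Sigma$ consists of maps $1+v\otimes\psi$ with $\psi(v)=0$. All these forms $\psi$ are proportional, so $\Sigma$ is virtually cyclic. As $\ell$ is a cusp, $\Sigma\cap H$ contains a transvection, and so has finite index in $\Sigma$. The index $[\Delta:\Delta\cap H]$ is the sum of the indices $[\Sigma:\Sigma\cap H]$ over representatives of the $(\Delta\cap H)$-orbits in $\Delta\ell_0$. It is therefore finite.

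\subsubsection*{Fifth step}
\emph{Let $M$ be the commensurator of $H$ in $\GL_n(\Z)$. Then $M\cap\Gamma$ is a finitely generated, virtually free, maximal subgroup of infinite index in $\Gamma$.}

The group $M$ preserves $\mathcal C(H)$. This set is nonempty and, by Lemma \ref{lem:V}, does not contain all rational lines. So $M\ne\GL_n(\Z)$, and by the second step $M$ has infinite index. By the fourth step $[M:H]<\infty$. Thus $M$ and $M\cap\Gamma$ are finitely generated and virtually free.

Let $M\cap\Gamma\le\Delta\le\Gamma$. If $\Delta$ has finite index, then $\Delta=\Gamma$, because $H\cap\Gamma$ is profinitely dense in $\Gamma$. Otherwise the fourth step shows that $\Delta$ is commensurable with $H$, so $\Delta\le M$. Hence $M\cap\Gamma$ is maximal in $\Gamma$.

\subsubsection*{Sixth step}
\emph{As $T$ varies we obtain infinitely many conjugacy classes.}

Since $M$ is the commensurator of $M\cap\Gamma$, it suffices to distinguish the groups $M$ up to conjugacy in $\GL_n(\Z)$. For $\ell\in\mathcal C(M)$, let $\nu(\ell)\in(0,\infty]$ be the volume of the convex hull of $Y(\ell)$, normalized by the image of $\Z^n$ in $V/\ell$. If $\nu(\ell)$ is finite, then $Y(\ell)$ is bounded and $\ell$ is a cusp. As $\nu$ is constant on orbits, it takes finitely many values. Its minimum $\nu(M)>0$ is an invariant of the conjugacy class of $M$.

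Every line in $\mathcal C(M)$ is a limit of cusps, as one sees by applying powers of the corresponding transvection to another cusp. By Lemma \ref{lem:pp}(4), all these lines satisfy $\|x\|_j\le|f_j(x)|$ for every $j$. Take the vertex $j$ with $u_j=A^T(1,0)$. Then $L_j=0$, and $(f_j,c)$ identifies the image of $\Z^n$ in $V/\R v_j$ with $\Z^{m+1}$. On $Y(\R v_j)$ we have $|f_j|=1$ and $\eta|u_j||c|\le1$. Therefore
$$0<\nu(M)\le2\left(\frac{2}{\eta\,|A^T(1,0)|}\right)^{m}.$$
With $\eta$ fixed, the right hand side tends to $0$ as $T\to\infty$. So $\nu(M)$ takes infinitely many values.
\end{proof}

\end{document}
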